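\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divv}{div}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\title{Goppa Codes beyond the Drinfeld--Vl\u{a}du\c{t} Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Riemann--Roch theorem can show that a family of algebraic geometry codes
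over $\F_q$ has positive rate only if its designed relative distance is
below $1-1/(\sqrt{q}-1)$. We show that the codes themselves are subject to
no such restriction. For every $q=p^m$ with $m\ge 2$ we construct curves over
$\F_q$ with $n\to\infty$ rational points, carrying divisors of degree
$2mn/(p^{m-1}-1)$ whose Riemann--Roch spaces have dimension at least a constant
times $n$.

It follows that, in any fixed characteristic, the supremum of the designed
relative distances of asymptotically good Goppa codes is $1-q^{-1+o(1)}$.
The exponent matches the Plotkin bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a curve of genus $g$ over $\F_q$; curves are smooth, projective and
geometrically irreducible unless we say otherwise. Let $S$ be a set of $n$
rational points of $X$, and let $G$ be a divisor of degree less than $n$ with
support disjoint from $S$. Goppa \cite{Goppa} observed that evaluating the
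Riemann--Roch space $L(G)$ at $S$ gives a linear code of length $n$ and
dimension $\ell(G)=\dim L(G)$, whose minimum distance is at least the
\emph{designed distance} $n-\deg G$. When $q$ is a square, Ihara \cite{Ihara}
and Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ} found modular curves with
$n/g\to\sqrt{q}-1$. These give asymptotically good codes of every designed
relative distance below $1-1/(\sqrt{q}-1)$. Garcia and Stichtenoth \cite{GS}
wrote down explicit curves with the same limit, and Bassa, Beelen, Garcia and
Stichtenoth \cite{BBGS} constructed good towers over all non-prime fields.
Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that $\limsup n/g\le\sqrt{q}-1$
in any family with $g\to\infty$.

Far less is known about larger designed distances. Here $\deg G$ is
asymptotically smaller than the genus, so $G$ has to be an extremely special
divisor. Ben-Aroya and Ta-Shma \cite{BT} drew attention to this range by using
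it to construct small-bias sets, and they asked how large the Riemann--Roch
spaces can be there. Their paper includes an upper bound due to Voloch. Their
construction uses Hermitian curves, so $q$ grows with $n$. Xing \cite{Xing}
showed that Goppa codes attain the Gilbert--Varshamov bound, but this concerns
the true minimum distance rather than the designed one. Recently Maeda
\cite{Maeda} obtained asymptotically good codes over $\F_{p^2}$ by evaluating
Siegel modular forms of fixed weight at superspecial points. We know of no
earlier family of curves, over any fixed finite field, for which $\ell(G)/n$
stays bounded away from $0$ while $\deg G/n$ tends to a limit below
$1/(\sqrt{q}-1)$.

In this paper we ask how small this limit can be. Call $\varepsilon>0$
\emph{attainable over $\F_q$} if there are a constant $c>0$ and triples
$(X,S,G)$ over $\F_q$, with $n=\#S$ arbitrarily large, such that
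\[
\deg G\le\varepsilon n \qquad\text{and}\qquad \ell(G)\ge cn.
\]
Write $\varepsilon_q$ for the infimum of the attainable values. The Plotkin
bound takes the following form.

\begin{lemma}\label{lem:plotkin}
For every prime power $q$ we have $\varepsilon_q\ge 1/q$.
\end{lemma}

Thus for square $q$ the classical results place $\varepsilon_q$ between $1/q$ and
$1/(\sqrt{q}-1)$. We show that in fixed characteristic the truth is close to
the first of these.

\begin{mainthm}
Let $r$ be a prime power, let $m\ge 2$ and $l\ge 2m$ be integers, and put
$q=r^m$ and
\[
c=\binom{l-m-1}{m-1}\cdot\frac{1}{r^{m-1}-1}\cdot
\prod_{j=1}^{m-2}\frac{1}{r^j-1+l}.
\]
For arbitrarily large $n$ there are a curve $X/\F_q$, a set
$S\subseteq X(\F_q)$ of size $n$, and an effective divisor $G$ on $X$ with
support disjoint from $S$, such that
\[
\deg G=\frac{l}{r^{m-1}-1}\cdot n
\qquad\text{and}\qquad
\ell(G)\ge cn.
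\]
\end{mainthm}

One reason for caring about the designed distance is that it is additive in the
divisor: a non-zero polynomial of degree $t$ in elements of $L(G)$ lies in
$L(tG)$ when $G$ is effective, so it either vanishes identically on $X$ or has at most
$t\deg G$ zeros in $S$. The theorem also says something about functions of low
degree. A non-constant function on a curve with $n$ rational points has degree
at least $n/(q+1)$. For $r=2$ and $l=2m$ our curves carry exponentially many
functions whose degree is within a factor $O(\log q)$ of this minimum.

\subsection*{The Classical Approach to the Problem}
The usual way to bound $\ell(G)$ from below is Riemann's inequality
$\ell(G)\ge\deg G+1-g$. There are two obstacles to using it here:
\begin{itemize}
\item By the Drinfeld--Vl\u{a}du\c{t} bound the right-hand side is eventually
negative when $\deg G/n$ tends to a limit below $1/(\sqrt{q}-1)$, whatever
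curves are chosen.
\item A general divisor class of degree less than $g$ has no sections, so
both $X$ and $G$ must be very special.
\end{itemize}

\subsection*{Our Approach}
We produce the sections on a variety of higher dimension and restrict them to
a curve. Consider Drinfeld modules
\[
\varphi_T(x)=g_1x^{r}+g_2x^{r^2}+\cdots+g_mx^{r^m}
\]
with a level structure. The coefficient $g_j$ is a modular form of weight
$r^j-1$. Our curve is a component of the locus $g_1=\cdots=g_{m-2}=0$. Its
supersingular points are the zeros of $g_{m-1}$, and the level structure can be
chosen so that they are all rational over $\F_{r^m}$. There are therefore
$r^{m-1}-1$ rational points for each unit of degree of the bundle of weight one
forms. The curves themselves are not new in kind: families of Drinfeld modules
with only two non-zero coefficients underlie the towers of \cite{BBGS}, and
Gekeler \cite{Gekeler} studied them with full level structure. What we add is
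that the forms of weight $2m$ already grow in proportion to the number of
points. We prove this on the whole moduli space using the Cartier operator, and
then show that each of the $m-2$ restrictions costs only a constant factor.

\subsection*{The Threshold $\varepsilon_q$}
Taking $r$ prime and $l=2m$ in the Main Theorem gives the upper bound in the
following result.

\begin{thm}\label{thm:threshold}
Let $p$ be a prime and $q=p^m$ with $m\ge 2$. Then
\[
\frac1q\;\le\;\varepsilon_q\;\le\;\frac{2m}{p^{m-1}-1}.
\]
In particular $\varepsilon_q=q^{-1+o(1)}$ as $q\to\infty$ in fixed
characteristic. Moreover $\varepsilon_q<1/(\sqrt{q}-1)$ for all but finitely
many prime powers $q=p^m$ with $m\ge3$.
\end{thm}

In characteristic $2$ the two bounds differ by a factor of about $4\log_2q$. We
do not close this gap, and we obtain nothing new when $q$ is a prime or the
square of a prime. Some numerical values are listed in
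Section~\ref{sec:tables}.

\section{Counting Zeros: Proof of Lemma~\ref{lem:plotkin}}

Let $d=\ell(G)\ge1$. The line bundle $\cO(G)$ has $q^d-1$ non-zero global
sections. Vanishing at a rational point is a single $\F_q$-linear condition, so
each point of $S$ is a zero of at least $q^{d-1}-1$ of them. Each of them has at
most $\deg G$ zeros. Hence
\[
\frac{\deg G}{n}\ge\frac{q^{d-1}-1}{q^d-1}.
\]
If $d\ge cn$ and $n\to\infty$, then the right-hand side tends to $1/q$. This
proves the lemma.

\section{Level Structures and Rings of Modular Forms}\label{sec:rings}

From now on we fix $r$, $m$ and $q=r^m$ as in the Main Theorem. We write $p$
for the characteristic, $k=\F_q$, and $w_j=r^j-1$. Let
\[
B=k[g_1,\dotsc,g_m],\qquad \deg g_j=w_j,\qquad \Delta=g_m.
\]
Let $A=\F_r[T]$ and $a=T-1$. Let $\varphi$ be the Drinfeld $A$-module of rank
$m$ over $B[1/\Delta]$ given by
\begin{equation}\label{eqn:phi}
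\varphi_T(x)=\sum_{j=1}^m g_jx^{r^j}.
\end{equation}
Thus $b\mapsto\varphi_b$ is an $\F_r$-algebra homomorphism from $A$ to the ring
of $\F_r$-linear polynomials under composition.

\subsection{Level structures}
Let $s\ge1$. The polynomial $\varphi_{a^s}$ has derivative $\pm1$, and its
leading coefficient is a power of $\Delta$. Its kernel $\varphi[a^s]$ is
therefore finite \'etale over $B[1/\Delta]$, and the geometric fibres are free
$A/a^s$-modules of rank $m$. Let $Y\subseteq\varphi[a^s]^m$ be the open and closed
subscheme of bases $(x_1,\dotsc,x_m)$. It is a $\GL_m(A/a^s)$-torsor over
$B[1/\Delta]$. If we give $x$ degree $-1$, then every $\varphi_b(x)$ is
homogeneous of degree $-1$. So $\Gm$ acts on $Y$, commuting with
$\GL_m(A/a^s)$, and the ring $\cO(Y)$ is $\Z$-graded with $\deg x_i=-1$.

Let $H$ be the central subgroup of $\GL_m(A/a^s)$ generated by the scalar
$T=1+a$. As $T^{p^e}=1+a^{p^e}$, we have
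\begin{equation}\label{eqn:H}
\#H<ps.
\end{equation}
Put
\[
E=\cO(Y)^H,\qquad D=[\GL_m(A/a^s):H].
\]
Then $E$ is a graded finite \'etale $B[1/\Delta]$-algebra of rank $D$.

The basis $\varphi_{a^{s-1}}(x_1),\dotsc,\varphi_{a^{s-1}}(x_m)$ of
$\varphi[a]$ has $q-1$ non-trivial $\F_r$-linear combinations. These vanish
nowhere on $Y$, and they are fixed by $H$ because $T\equiv1\pmod a$. Their
reciprocals $\xi_1,\dotsc,\xi_{q-1}$ are thus units of $E$ of degree $1$. (The
ring that they generate was studied by Pink and Schieder \cite{PS}.) From
$\varphi_a(x)=-x\prod_\nu(1-\xi_\nu x)$ we obtain
\begin{equation}\label{eqn:xi}
\prod_{\nu=1}^{q-1}(Z-\xi_\nu)=Z^{q-1}-\sum_{j=1}^m g_jZ^{q-r^j}.
\end{equation}
The group $\F_r^\times$ permutes the $\xi_\nu$ freely by multiplication. Let
$h$ be the product of a set of orbit representatives. Then
\begin{equation}\label{eqn:h}
h^{r-1}=\pm\Delta,\qquad \deg h=\frac{q-1}{r-1}.
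\end{equation}

\subsection{The strata}
For $0\le j\le m-1$ let
\[
B^{(j)}=B/(g_1,\dotsc,g_j)=k[g_{j+1},\dotsc,g_m],
\qquad E^{(j)}=E/(g_1,\dotsc,g_j).
\]
The ring $E^{(j)}$ is finite \'etale of rank $D$ over $B^{(j)}[1/\Delta]$, and
so it is smooth over $k$. Let $R^{(j)}$ be the integral closure of $B^{(j)}$ in
$E^{(j)}$. This is a finite product of normal domains. It is finite over
$B^{(j)}$, and $R^{(j)}[1/\Delta]=E^{(j)}$. It is a graded subring of $E^{(j)}$
\cite[Chapter V, \S1.8]{Bourbaki}, and an element $f$ of degree $l$ satisfies an
equation
\begin{equation}\label{eqn:integral}
f^e+b_1f^{e-1}+\cdots+b_e=0,\qquad b_i\in B^{(j)}\text{ homogeneous of degree }il.
\end{equation}
Since $E^{(j)}$ is reduced, $R^{(j)}$ has no non-zero elements of negative
degree. We think of its degree $l$ part $R^{(j)}_l$ as the space of modular
forms of weight $l$ on the $j$-th stratum, and we write
\[
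d_j(l)=\dim_k R^{(j)}_l .
\]
By \eqref{eqn:xi} the images of the $\xi_\nu$ lie in $R^{(j)}_1$.
Multiplication by $\xi_1$ is injective, so $d_j(l)$ is non-decreasing in $l$.

\begin{lemma}\label{lem:restrict}
For $1\le j\le m-1$ and $l\ge0$ we have
\[
d_j(l)\ge\frac{w_j}{w_j+l}\cdot d_{j-1}(l).
\]
\end{lemma}
\begin{proof}
The quotient map $E^{(j-1)}\to E^{(j)}$ carries $R^{(j-1)}$ into $R^{(j)}$. We
claim that its kernel on $R^{(j-1)}$ is $g_jR^{(j-1)}$. An element $f$ of this
kernel can be written as $g_jf'$ with $f'\in E^{(j-1)}$. Then $f'$ is regular at
every height one prime of $R^{(j-1)}$ that does not contain $\Delta$. A height
one prime containing $\Delta$ lies over the prime $(\Delta)$ of $B^{(j-1)}$, by
going down. It therefore does not contain $g_j$, and $f'=f/g_j$ is regular there
too. By normality $f'\in R^{(j-1)}$, which proves the claim.

It follows that $d_{j-1}(t)\le d_j(t)+d_{j-1}(t-w_j)$ for every $t$. We apply
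this with $t=l,\,l-w_j,\,l-2w_j,\dotsc$ until $t$ becomes negative. Using the
monotonicity of $d_j$, we find
\[
d_{j-1}(l)\le\sum_{0\le i\le l/w_j}d_j(l-iw_j)
\le\Bigl(1+\frac{l}{w_j}\Bigr)\,d_j(l).\qedhere
\]
\end{proof}

\section{A Generation Problem for Top Differentials}\label{sec:cartier}

Let $\kb$ be an algebraically closed field of characteristic $p$, and let
$P=\kb[y_1,\dotsc,y_m]$ with $\deg y_i=1$. Let $R$ be a finite product of normal
graded domains, each of which is a finite graded extension of $P$, and let
$\rho$ be the rank of $R$ over $P$. Write $\Omega$ for the module of regular
$m$-forms on the smooth locus of $\Spec R$. The singular locus has codimension
at least $2$, so $\Omega$ is the reflexive hull of $\bigwedge^m\Omega_{R/\kb}$.
It is graded by the rule $\deg df=\deg f$, and it is a finitely generated
torsion-free $P$-module of rank $\rho$.

We need to know in which degree $\Omega$ is sure to contain $\rho$ independent
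elements. The answer does not depend on $R$. The proof below is a graded form
of the Frobenius argument used by Smith \cite{Smith} and Keeler \cite{Keeler}
in their work on Fujita's conjecture.

\begin{prop}\label{prop:cartier}
The space $\Omega_m$ contains $\rho$ elements that are linearly independent
over $P$. Consequently
\[
\dim\Omega_t\ge\rho\cdot\binom{t-1}{m-1}\qquad\text{for all $t\ge m$.}
\]
\end{prop}
\begin{proof}
We use the Cartier operator $\cC$ on top forms (see for example
\cite[Section 1.3]{BK}). On any smooth $\kb$-variety this is a canonical,
additive, surjective endomorphism of the sheaf of top forms, and it satisfies
$\cC(f^p\eta)=f\,\cC(\eta)$. In particular it acts on $\Omega$, and it is
surjective on rational $m$-forms.

An element $\mu\in\kb^\times$ acts on $R$ by a $\kb$-algebra automorphism, which
multiplies $\Omega_t$ by $\mu^t$ and commutes with $\cC$. For $\eta\in\Omega_t$
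it therefore sends $\cC(\eta)$ to $\cC(\mu^t\eta)=\mu^{t/p}\,\cC(\eta)$. Hence
$\cC(\Omega_t)\subseteq\Omega_{t/p}$, where the right-hand side is $0$ if
$p\nmid t$.

Suppose that $\Omega$ is generated over $P$ by homogeneous elements of degree at
most $b$. Choose $Q=p^e>b$ and put $N=\cC^e(\Omega)$. This is a graded
$P$-submodule of $\Omega$, with $N_t=\cC^e(\Omega_{Qt})$. It has rank $\rho$.
Indeed, any $\eta\in\Omega$ equals $\cC^e(\eta')$ for a rational form $\eta'$.
There is a non-zero $f\in P$ with $f^Q\eta'\in\Omega$, and then
$f\eta=\cC^e(f^Q\eta')\in N$.

Now let $t\ge m+1$. The space $\Omega_{Qt}$ is spanned by products of a
generator with a monomial in the $y_i$ of degree at least $Qt-b>Qm$. Such a
monomial is divisible by $y_i^Q$ for some $i$. Thus
$\Omega_{Qt}=\sum_iy_i^Q\,\Omega_{Q(t-1)}$, and applying $\cC^e$ gives
\[
N_t=\sum_{i=1}^m y_iN_{t-1}.
\]
So $N$ is generated by homogeneous elements of degree at most $m$. Among these
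we can choose $\rho$ that are linearly independent over $P$. Multiplying each by
a suitable power of $y_1$ puts them in $\Omega_m$. They span a free $P$-module,
whose part of degree $t$ has dimension $\rho\binom{t-1}{m-1}$.
\end{proof}

\section{Modular Forms of Small Weight}

In this section we use Proposition~\ref{prop:cartier} to bound $d_0(l)$ from
below. The point is to show that a top differential of degree $t$ gives a
modular form of weight $t+m$. This requires a bound for the wild ramification of
the level structure along $\Delta=0$. The bound has to be precise, since each
additional power of $\Delta$ would raise the weight by $q-1$.

\subsection{Ramification at the boundary}
Let $K\supseteq\F_r$ be a field that is complete for a discrete valuation $v$
with value group $\Z$. The residue field need not be perfect. We keep the name
$v$ for the extension of $v$ to $\overline K$. Let $\varphi$ be given by
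\eqref{eqn:phi}, where now
\begin{equation}\label{eqn:local}
g_1,\dotsc,g_m\in\cO_K,\qquad v(g_{m-1})=0,\qquad v(g_m)=1.
\end{equation}
Then $\varphi$ has stable reduction of rank $m-1$. We shall need the following
case of Tate uniformization \cite[Proposition 7.2]{Drinfeld}.

\begin{thm}[Drinfeld]\label{thm:tate}
There are a Drinfeld $A$-module $\psi$ of rank $m-1$ over $\cO_K$, for which
$\psi_T$ has unit leading coefficient, and a Galois-stable subgroup
$\Lambda\subset K^{\mathrm{sep}}$ with the following properties. The group
$\Lambda$ is a free $A$-module of rank $1$ under $\psi$, and it has finitely many
elements in every ball. The entire function
\[
e_\Lambda(z)=z\prod_{0\ne\lambda\in\Lambda}\Bigl(1-\frac z\lambda\Bigr)\in K[[z]]
\]
satisfies $e_\Lambda\circ\psi_b=\varphi_b\circ e_\Lambda$ for all $b\in A$.
\end{thm}

The map $e_\Lambda:\overline K\to\overline K$ is surjective with kernel
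$\Lambda$, so $\varphi[b]=e_\Lambda\bigl(\psi_b^{-1}(\Lambda)\bigr)$. Note also
that $\psi_b$ and $\varphi_b$ have the same linear coefficient.

\begin{lemma}\label{lem:different}
Assume \eqref{eqn:local}, and let $s\ge1$. The extension $K(\varphi[a^s])/K$ has
degree at least $r^{(m-1)s}$, and its different $\fD$ satisfies
\[
v(\fD)<\frac{r}{r-1}.
\]
\end{lemma}
\begin{proof}
Let $\lambda$ generate $\Lambda$. We have $v(\lambda)<0$, since otherwise the
infinite set $\Lambda$ would be bounded. If $v(z)<0$ and $b\ne0$, then
$v(\psi_b(z))=r^{(m-1)\deg b}\,v(z)$. So $v(\lambda)$ is the largest valuation of
a non-zero element of $\Lambda$, and $v(e_\Lambda(z))=v(z)$ whenever
$v(z)>v(\lambda)$.

For $i\ge1$ choose $z_i$ with $\psi_{a^i}(z_i)=\lambda$. Then
$e_\Lambda(z_i)\in\varphi[a^i]$, and
\begin{equation}\label{eqn:val}
v(e_\Lambda(z_i))=v(z_i)=v(\lambda)/r^{(m-1)i}.
\end{equation}
The Newton polygon of $\varphi_a$ has vertices $(1,0)$, $(r^{m-1},0)$ and
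$(r^m,1)$, so its non-integral roots have valuation $-1/(r^m-r^{m-1})$. Taking
$i=1$ in \eqref{eqn:val} shows that
\[
v(\lambda)=-\frac1{r-1}.
\]
Taking $i=s$ now gives the bound for the degree.

For the different we use a tower of three extensions. The Galois group acts on
$\Lambda$ through $A^\times=\F_r^\times$, so $\lambda^{r-1}\in K$. Hence
$K_1=K(\lambda)$ is totally and tamely ramified of degree $r-1$ over $K$, with
uniformizer $1/\lambda$. Its different has valuation $(r-2)/(r-1)$.

The polynomial $\psi_{a^s}$ has degree $M=r^{(m-1)s}$. Its coefficients are
integral, and its linear and leading coefficients are units. Therefore
$K_2=K_1(\psi[a^s])$ is unramified over $K_1$, and the non-zero elements of
$\psi[a^s]$ are units.

Finally let $K_3=K_2(z_s)$. By \eqref{eqn:val} this extension has ramification
index $M$, equal to its degree, and $\pi=1/z_s$ is a uniformizer. So
$\cO_{K_3}=\cO_{K_2}[\pi]$. The other conjugates of $\pi$ are the elements
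$1/(z_s+\beta)$ with $0\ne\beta\in\psi[a^s]$, and
\[
v\Bigl(\frac1{z_s}-\frac1{z_s+\beta}\Bigr)
=v\Bigl(\frac{\beta}{z_s(z_s+\beta)}\Bigr)=\frac{2}{M(r-1)}.
\]
Adding the three contributions, we obtain
\[
v(\fD_{K_3/K})=\frac{r-2}{r-1}+0+\frac{2(M-1)}{M(r-1)}<\frac r{r-1}.
\]

The $A$-module $\psi_{a^s}^{-1}(\Lambda)$ is generated by $z_s$ and $\psi[a^s]$,
so it lies in $K_3$. As $K_3$ is complete, it also contains the image
$\varphi[a^s]$ of this module under $e_\Lambda$. The lemma follows from the
transitivity of the different.
\end{proof}

\subsection{From differentials to modular forms}
We return to the notation of Section~\ref{sec:rings}.

\begin{prop}\label{prop:forms}
For every $s\ge1$ and $l\ge2m$ we have
\[
d_0(l)\ge\frac{D}{w_1w_2\cdots w_m}\cdot\binom{l-m-1}{m-1}.
\]
\end{prop}
\begin{proof}
Let $\kb$ be an algebraic closure of $k$, and write $\overline B$,
$\overline E$ and $R$ for the base changes of $B$, $E$ and $R^{(0)}$ to $\kb$.
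Since $k$ is perfect, $R$ is the integral closure of $\overline B$ in
$\overline E$. It is a product of normal graded domains of dimension $m$.

By \eqref{eqn:xi} the subring $\kb[\xi_1,\dotsc,\xi_{q-1}]$ contains
$\overline B$, so $R$ is finite over it. This subring is generated in degree
$1$. By Noether normalization there are linear combinations $y_1,\dotsc,y_m$ of
the $\xi_\nu$ such that $R$ is finite over the polynomial ring
$P=\kb[y_1,\dotsc,y_m]$. We are therefore in the setting of
Section~\ref{sec:cartier}. As $R$ has rank $D$ over $\overline B$ and rank $\rho$
over $P$, its Hilbert series is asymptotic as $t\to1$ both to
$D\prod_j(1-t^{w_j})^{-1}$ and to $\rho\,(1-t)^{-m}$. Thus
\[
\rho=\frac{D}{w_1w_2\cdots w_m}.
\]

Consider the rational $m$-form
\[
\theta=h^{-r}\,dg_1\wedge\cdots\wedge dg_m .
\]
By \eqref{eqn:h} its degree is
\[
\sum_{j=1}^m(r^j-1)-\frac{r(q-1)}{r-1}=-m.
\]
We claim that $\Omega\subseteq R\,\theta$. The ring $\overline E$ is \'etale over
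$\overline B[1/\Delta]$ and $h$ is a unit in it. So any $\eta\in\Omega$ can be
written as $f\theta$ with $f\in\overline E=R[1/\Delta]$. By normality it suffices
to show that $f$ is regular at each height one prime $\fP$ of $R$ above
$(\Delta)$. Let $v$ be the valuation at $\fP$, scaled so that $v(\Delta)=1$.

The scheme $\Spec R$ is smooth over $\kb$ at $\fP$. The form
$dg_1\wedge\cdots\wedge dg_m$ is a local generator of the top forms multiplied by
a Jacobian determinant, and this determinant generates the K\"ahler different of
$R$ over $\overline B$ at $\fP$. A quasi-finite morphism between smooth varieties
of the same dimension is a flat local complete intersection, so its K\"ahler
different is the usual different $\fD_\fP$
\cite[Discriminants and Differents]{Stacks}. Since $\eta$ is regular at $\fP$, we
conclude that
\[
v(f)\ge v(h^r)-v(\fD_\fP)=\frac r{r-1}-v(\fD_\fP).
\]
Let $K$ be the completion of $\kb(g_1,\dotsc,g_m)$ at $\Delta$. Then
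\eqref{eqn:local} holds, and the completion at $\fP$ is a subextension of
$K(\varphi[a^s])/K$. Lemma~\ref{lem:different} gives $v(f)>0$, which proves the
claim.

Hence $\Omega_{l-m}\subseteq R_l\,\theta$. The result now follows from
Proposition~\ref{prop:cartier} with $t=l-m$.
\end{proof}

\section{The Curves and their Rational Points}\label{sec:curves}

We now work on the stratum $j=m-2$, where
$\varphi_T(x)=g_{m-1}x^{r^{m-1}}+\Delta x^q$. Write $u=\xi_1$. This is a unit of
degree $1$, so
\[
E^{(m-2)}=F[u,u^{-1}],
\]
where $F$ is the part of degree $0$. Thus $C^\circ=\Spec F$ is a smooth affine
curve over $k$, possibly disconnected. Let $C$ be its smooth completion. Put
\[
\gamma=g_{m-1}/u^{w_{m-1}}\in F,\qquad \delta=\Delta/u^{w_m}\in F^\times .
\]
Let $\Sigma\subset C^\circ$ be the subscheme $\gamma=0$, and define a divisor $W$ on
$C$ by
\[
W=\sum_{y} W_y\cdot y,\qquad W_y=\max_\nu\bigl(-\ord_y(\xi_\nu/u)\bigr),
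\]
where $y$ runs over the closed points. It is effective, since $\xi_1/u=1$, and
it is supported on $C\setminus C^\circ$.

\begin{lemma}\label{lem:points}
The scheme $\Sigma$ is reduced and consists of $D/(q-1)$ points, all of them
rational over $\F_q$. Every connected component of $C$ contains at least
$r^{(m-1)s}/\bigl(ps(q-1)\bigr)$ of these points. In particular every component
is geometrically irreducible.
\end{lemma}
\begin{proof}
We have $E^{(m-1)}=F'[u,u^{-1}]$ with $F'=F/(\gamma)$. This ring is finite
\'etale over $k[\Delta,\Delta^{-1}]$, so $F'$ is a finite \'etale $k$-algebra.
As $\Delta=\delta u^{q-1}$, the ring $E^{(m-1)}$ is free of rank $q-1$ over
$F'[\Delta,\Delta^{-1}]$. Hence $D=(q-1)\dim_kF'$.

Let $X$ be a connected component of $C$. It corresponds to a connected component
of $\Spec E^{(m-2)}$, say of degree $D_X$ over $B^{(m-2)}[1/\Delta]$. The same
count shows that $X$ contains $D_X/(q-1)$ geometric points of $\Sigma$. Let
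$K_0=k(g_{m-1},\Delta)$. Over our stratum, each connected component of $Y$ has
function field $K_0(\varphi[a^s])$, and $Y\to\Spec E$ has degree $\#H$. So
\[
D_X\cdot\#H\ge[K_0(\varphi[a^s]):K_0]\ge r^{(m-1)s},
\]
by Lemma~\ref{lem:different} applied to the completion of $K_0$ at $\Delta$.
Together with \eqref{eqn:H} this gives the stated lower bound.

Next we prove rationality. A $\kb$-point of $\Sigma$ is a $\Gm$-orbit of
$\kb$-points of $\Spec E^{(m-1)}$. Each orbit contains a point with $\Delta=1$.
Such a point is an $H$-orbit of bases $(x_1,\dotsc,x_m)$ of the $a^s$-torsion of
the module $\varphi_T(x)=x^q$. The $q$-power Frobenius sends this basis to
\[
(x_1^q,\dotsc,x_m^q)=\bigl(\varphi_T(x_1),\dotsc,\varphi_T(x_m)\bigr),
\]
which lies in the same $H$-orbit because $T\in H$. So the point is rational over
$\F_q$. Finally, a smooth connected curve with a rational point is geometrically
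irreducible.
\end{proof}

\begin{lemma}\label{lem:divisor}
On $C$ we have $\divv(\gamma)=\Sigma-w_{m-1}W$. For every $l\ge0$ the map
$f\mapsto f/u^l$ is an injection $R^{(m-2)}_l\to L(lW)$.
\end{lemma}
\begin{proof}
By \eqref{eqn:xi} the functions $\xi_\nu/u$ are the roots of
\[
Z^{q-1}-\gamma Z^{q-r^{m-1}}-\delta .
\]
The Newton polygon of this polynomial at a closed point $y$ of $C$ gives
\begin{equation}\label{eqn:W}
W_y=\max\Bigl\{\frac{-\ord_y\gamma}{w_{m-1}},\ \frac{-\ord_y\delta}{w_m}\Bigr\}.
\end{equation}

Let $J=g_{m-1}^{w_m}/\Delta^{w_{m-1}}=\gamma^{w_m}/\delta^{w_{m-1}}$. The ring
$F$ is integral over the degree $0$ part of $k[g_{m-1},\Delta,\Delta^{-1}]$. That
part is spanned by monomials whose $w_m$-th powers are non-negative powers of
$J$. So $F$ is integral over $k[J]$, and $J$ must have a pole at every
$y\notin C^\circ$. At such a point the first term in \eqref{eqn:W} is the larger
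one, and so $\ord_y\gamma=-w_{m-1}W_y$. On $C^\circ$ the divisor of $\gamma$ is
$\Sigma$ by definition. This proves the first assertion.

By \eqref{eqn:W} we have $\gamma\in L(w_{m-1}W)$ and $\delta\in L(w_mW)$. Hence
$b/u^t\in L(tW)$ for every $b\in B^{(m-2)}$ that is homogeneous of degree $t$.
Let $f\in R^{(m-2)}_l$. Dividing \eqref{eqn:integral} by $u^{el}$ gives a monic
equation for $f/u^l$ whose $i$-th coefficient lies in $L(ilW)$. It follows that
$\ord_y(f/u^l)\ge-lW_y$ for all $y$.
\end{proof}

\section{Proof of Main Theorem}

Fix $l\ge2m$ and let $s\ge1$. We combine Proposition~\ref{prop:forms} with
Lemma~\ref{lem:restrict} for $j=1,\dotsc,m-2$. Since $w_m=q-1$,
Lemma~\ref{lem:points} gives
\[
d_{m-2}(l)\ \ge\ \frac{D}{w_1\cdots w_m}\binom{l-m-1}{m-1}
\prod_{j=1}^{m-2}\frac{w_j}{w_j+l}
\ =\ c\cdot\frac{D}{q-1}\ =\ c\cdot\#\Sigma ,
\]
where $c$ is the constant in the statement. By Lemma~\ref{lem:divisor},
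\[
\sum_X\ell(lW|_X)\ \ge\ d_{m-2}(l)\ \ge\ c\sum_X\#(\Sigma\cap X),
\]
the sums being over the connected components $X$ of $C$. So there is a component
$X$ for which $\ell(lW|_X)\ge c\cdot\#(\Sigma\cap X)$. Put
\[
S=\Sigma\cap X,\qquad n=\#S,\qquad G=lW|_X .
\]
By Lemma~\ref{lem:points} the curve $X$ is geometrically irreducible, the points
of $S$ are rational, and $n\ge r^{(m-1)s}/\bigl(ps(q-1)\bigr)$, which tends to
infinity with $s$. The divisor $G$ is effective, and its support is disjoint from
$S$. Taking degrees in Lemma~\ref{lem:divisor} gives
$n=w_{m-1}\deg(W|_X)$. Hence $\deg G=ln/(r^{m-1}-1)$, and the Main Theorem is
proved.

\bigskip

We deduce Theorem~\ref{thm:threshold}. The lower bound is
Lemma~\ref{lem:plotkin}, and the upper bound is the Main Theorem with $r=p$ and
$l=2m$. For fixed $p$ the upper bound is $O(q^{-1}\log q)$. If
$p^{m/2-1}\ge2m$, then
\[
2m(\sqrt q-1)\le p^{m-1}-2m<p^{m-1}-1,
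\]
and so $\varepsilon_q<1/(\sqrt q-1)$. Only finitely many pairs $(p,m)$ with
$m\ge3$ fail to satisfy $p^{m/2-1}\ge 2m$. This completes the proof.

\bigskip

\noindent\textbf{Remark.}
It is worth seeing why there is no conflict with the Drinfeld--Vl\u{a}du\c{t}
bound. That bound forces the genus of our curves to be at least
$(1+o(1))\,n/(\sqrt q-1)$, which for large $m$ is far greater than $\deg G$.
Each equation $g_j=0$ contributes $r^j-1$ to the weight of the canonical bundle,
so Riemann's inequality is useless in weight $2m$. Restriction to $g_j=0$,
on the other hand, kills only the multiples of $g_j$. As the proof of
Lemma~\ref{lem:restrict} shows, it is injective in weight $l$ as soon as
$r^j-1>l$. The equations that raise the genus the most are thus exactly those
that cost no sections.

\section{Tables}\label{sec:tables}

Table~\ref{tab:ratios} lists the ratio $n/\deg G=(p^{m-1}-1)/2m$ given by the
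Main Theorem for $r=p$ and $l=2m$. We compare it with $\sqrt q-1$, which bounds
every ratio at which Riemann's inequality can give positive rate, and with $q$,
which bounds all ratios at positive rate by Lemma~\ref{lem:plotkin}. Entries are
rounded to one decimal place.

\begin{table}[!htbp]
\caption{Rational points per unit of degree, at positive rate}\label{tab:ratios}
\begin{tabular}{crrr}
\hline
$q$ & Drinfeld--Vl\u{a}du\c{t} & Main Theorem & Plotkin\\
\hline\hline
$2^{11}$ & $44.3$ & $46.5$ & $2048$\\
$2^{12}$ & $63.0$ & $85.3$ & $4096$\\
$2^{16}$ & $255.0$ & $1024.0$ & $65536$\\
$2^{20}$ & $1023.0$ & $13107.2$ & $1048576$\\
$3^{7}$ & $45.8$ & $52.0$ & $2187$\\
$3^{10}$ & $242.0$ & $984.1$ & $59049$\\
$5^{5}$ & $54.9$ & $62.4$ & $3125$\\
$5^{6}$ & $124.0$ & $260.3$ & $15625$\\
$11^{4}$ & $120.0$ & $166.3$ & $14641$\\
$37^{3}$ & $224.1$ & $228.0$ & $50653$\\
\hline
\end{tabular}
\end{table}

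\end{document}
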